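\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rad}{rad}
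\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On logarithmic modules]{On logarithmic modules for irrational $C_2$-cofinite vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple, self-contragredient, $C_2$-cofinite vertex operator algebra has a logarithmic module in every non-semisimple block. Thus it is rational if and only if $L(0)$ acts semisimply on its modules. We also bound the $L(0)$-nilpotent rank of a block from below in terms of the Grothendieck ring. Both results come from a theorem on modular tensor categories, whose main ingredient is a linkage principle. The same theorem shows that a finite-dimensional Hopf algebra of finite exponent in characteristic zero is semisimple, which answers a question of Etingof and Gelaki.
\end{abstract}

\maketitle

\section{Introduction}

Irrational $C_2$-cofinite vertex algebras are studied as the chiral algebras of logarithmic conformal field theories \cite{CG}, \cite{Mi}. The name refers to modules on which $L(0)$ has Jordan blocks, and so far such modules have been found one family at a time. They exist for symplectic fermions \cite{Ab} and for the triplet algebra $\W(p)$ \cite{AM1}. For $\W_{2,p}$, Adamovi\'c and Milas \cite{AM2} obtained Jordan blocks of sizes $2$ and $3$ from the repeated roots of the minimal polynomial of $[\omega]$ in the Zhu algebra. Explicit constructions appear in \cite{AM3} and, for a principal $\W$-algebra of type $D_4$, in \cite{AV}. However, a non-split extension of two modules need not be logarithmic. To our knowledge, no general theorem has said that irrationality forces $L(0)$ to have a Jordan block anywhere.

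The same problem arises on the other side of the Kazhdan--Lusztig duality, where $e^{2\pi i L(0)}$ becomes the ribbon element of a quantum group. The {\em exponent} of a finite-dimensional Hopf algebra $H$ is the order of the Drinfeld element of its double. Etingof and Gelaki \cite{EG1} proved that in characteristic zero it is finite when $H$ is semisimple, and they asked about the converse (see also \cite{EG2}, \cite{E}). The converse is known for Hopf algebras with the dual Chevalley property, in particular for pointed ones \cite{LZ}.

This paper settles both problems. We call a vertex operator algebra $V=\bigoplus_{n\ge 0}V_n$ {\em strongly finite} if it is simple, self-contragredient and $C_2$-cofinite. We write $\Rep V$ for its category of grading-restricted generalized modules.

\begin{theorem}\label{thm-voa}
Let $V$ be strongly finite. Every block of $\Rep V$ which is not semisimple contains a logarithmic module. In particular, $V$ is rational if and only if $L(0)$ acts semisimply on all modules in the block of $V$.
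\end{theorem}

Earlier rationality criteria assume that the whole Zhu algebra is semisimple \cite{McR1}, or that the ordinary trace functions span a modular invariant space \cite{WY}. Theorem \ref{thm-voa} involves a single operator. It follows from a more precise categorical statement. The {\em Loewy length} of an algebra is the least $\ell$ such that the $\ell$-th power of its radical vanishes.

\begin{theorem}\label{thm-cat}
Let $\cC$ be a modular tensor category, not necessarily semisimple, over an algebraically closed field $k$ of characteristic zero. Let $K=\mathrm{Gr}(\cC)\otimes k$ be its Grothendieck algebra.
\begin{enumerate}
\item Open Hopf links give a bijection $b\mapsto K_b$ between the blocks of $\cC$ and the local factors of $K$.
\item $K_b=k$ if and only if the block $b$ is semisimple.
\item The twist has a Jordan block on some object of $b$ whose size is at least the Loewy length of $K_b$.
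\end{enumerate}
\end{theorem}

So if some fusion matrix of a strongly finite $V$ has a Jordan block of size $r$, then $V$ has a module of $L(0)$-nilpotent rank at least $r$. For $\W(p)$, Jordan blocks in the fusion matrices were found in \cite{FHST}. The closest general result is due to Gainutdinov and Runkel \cite{GR2}, who proved that $K$ is semisimple only if $\cC$ is. Part (2) is a block by block version of their theorem. Parts (1) and (3) appear to be new.

Our last result requires neither a braiding nor a pivotal structure.

\begin{theorem}\label{thm-exp}
A finite tensor category $\cA$ over $k$ is semisimple if and only if the squared braiding of its Drinfeld center has finite order. In particular, a finite-dimensional Hopf algebra over a field of characteristic zero has finite exponent if and only if it is semisimple.
\end{theorem}

To pass from Theorem \ref{thm-cat} to Theorem \ref{thm-voa} we use McRae's recent rigidity theorem \cite{McR2}. Theorems \ref{thm-cat} and \ref{thm-exp} do not depend on it.

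\section{The center of a modular tensor category}\label{sec-center}

Our reference for tensor categories is \cite{EGNO}. Throughout, $k$ is algebraically closed of characteristic zero. A {\em modular tensor category} $\cC$ is a finite ribbon category over $k$ with non-degenerate braiding; the various definitions of non-degeneracy agree by \cite{Sh2}. We write $\theta$ for the twist and
$$m_{M,X}=c_{X,M}\,c_{M,X}$$
for the squared braiding, so that $\theta_{M\otimes X}=(\theta_M\otimes\theta_X)m_{M,X}$.

Let $Z=\End(\id_\cC)$ and $J=\rad Z$. The algebra $Z$ is commutative. It is the product of the local algebras $Ze_b$, where $e_b$ is the projection onto the block $b$. Write
$$\theta=\theta_s\,e^{N},\qquad \theta_s\in\bigoplus_b ke_b,\quad N\in J.$$
The {\em nilpotent rank} $r_b$ of a block is the least $r$ with $N^re_b=0$. It is the size of the largest Jordan block of $\theta$ on $b$.

Let $\tr_X:\End(M\otimes X)\to\End(M)$ be the partial trace. It is additive in the usual sense: if an endomorphism preserves $M\otimes X'$ for a subobject $X'\subset X$, its partial trace is the sum of the partial traces over $X'$ and $X/X'$. For $X\in\cC$ and $z\in Z$ define $\phi_X\in Z$ and $X\star z\in Z$ by
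$$(\phi_X)_M=\tr_X(m_{M,X}),\qquad (X\star z)_M=\tr_X(z_{M\otimes X}).$$
The element $\phi_X$ is the {\em open Hopf link}. Both constructions are additive and multiplicative in $X$. Hence they give an algebra map $K\to Z$, $a\mapsto\phi_a$, and a $K$-module structure $a\star z$ on $Z$. We set
$$R'=\{\phi_a: a\in K\}\subset Z,\qquad \fB=\{a\star(\cdot):a\in K\}\subset\End_k(Z).$$

We shall use the modified trace \cite{GKP}, \cite{GR2}. This is a family of linear maps $t_P:\End(P)\to k$, indexed by the projective objects, such that
\begin{equation}\label{mtrace}
t_P(gf)=t_Q(fg),\qquad t_{P\otimes X}(h)=t_P(\tr_Xh)
\end{equation}
for $f:P\to Q$, $g:Q\to P$ and $h\in\End(P\otimes X)$. The pairing $(f,g)\mapsto t_P(gf)$ is non-degenerate.

If $G$ is a projective generator, then $A=\End(G)$ is therefore a symmetric algebra with center $Z$, and $z\mapsto t_G(z\,\cdot)$ identifies $Z$ with the space of symmetric linear functions on $A$. In particular, for each $X\in \cC$ there is a unique $w_X\in Z$ with
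$$t_P(w_Xf)=\mathrm{Tr}\big(f^*:\Hom(P,X)\to\Hom(P,X)\big)$$
for all projective $P$ and all $f\in\End(P)$. Let
$$R=\mathrm{span}\{w_X\},\qquad I=\{z\in Z: t_P(z_P)=0\ \text{for all projective }P\}.$$

\begin{lemma}\label{lem-R} We have:
\begin{enumerate}
\item $Z=R\oplus I$, and $a\mapsto a\star w_\one$ is a bijection $K\to R$.
\item $z\in R$ if and only if $t_P(zf)=0$ for all projective $P$ and all nilpotent $f\in\End(P)$.
\item $R$ is an ideal and $JR=0$. If $e_b\in R$, then $b$ is semisimple.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $w_X$ depends only on the class of $X$ in $K$. If $X_i$ are the simple objects and $P_i$ their projective covers, then $t_{P_i}(w_{X_j})=\delta_{ij}$. Moreover $X\star w_\one=w_{X^*}$, by (\ref{mtrace}) and the isomorphism $\Hom(P\otimes X,\one)\cong\Hom(P,X^*)$. This proves (1).

Nilpotent operators have trace zero. Conversely, a symmetric function on $A$ that vanishes on $\rad A$ is a combination of irreducible characters. This proves (2).

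If $z\in Z$, then $zf$ is nilpotent whenever $f$ is nilpotent or $z\in J$. So (2) shows that $R$ is an ideal with $JR=0$. If $e_b\in R$, then $t_G$ vanishes on the ideal $e_b\rad A$, which is then zero by non-degeneracy.
\end{proof}

Next we recall Lyubashenko's modular group action. Let $\cT$ be multiplication by $\theta$ on $Z$. Let $z\mapsto z^\vee$ be the algebra involution $z^\vee_M=(z_{M^*})^*$. It satisfies $\theta^\vee=\theta$ and $\phi_X^\vee=\phi_{X^*}$.

\begin{proposition}[\cite{Ly}, \cite{Sh1}, \cite{GR1}, \cite{GR2}]\label{prop-S}
There are $\cS\in GL(Z)$ and $\kappa\in k^\times$ such that:
\begin{enumerate}
\item $\cS^2(z)=z^\vee$ and $(\cS\cT)^3=\kappa\,\cS^2$;
\item $\cS(w_\one)$ is a nonzero multiple of $1$;
\item $\cS(X\star z)=\phi_{X^\sharp}\,\cS(z)$ for all $X\in \cC$ and $z\in Z$.
\end{enumerate}
Here either $X^\sharp=X$ for all $X$, or $X^\sharp=X^*$ for all $X$. The choice depends on orientation conventions and plays no role below.
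\end{proposition}

\begin{proof}
We indicate where these statements come from. The coend $\cL=\int^M M^*\otimes M$ is a Hopf algebra in $\cC$, with a two-sided integral $\Lambda$ and a non-degenerate Hopf pairing. Identify $Z$ with $\Hom(\cL,\one)$. Then $\cS=\Omega\rho$, where
$$\rho:Z\to\Hom(\one,\cL),\qquad \rho(z)=(z\otimes\id)\Delta\Lambda,$$
is bijective, and $\Omega:\Hom(\one,\cL)\to Z$ is the algebra isomorphism defined by the pairing. For a suitable normalization of $\Lambda$, part (1) consists of the modular relations of \cite{Ly}.

The element $\rho^{-1}(1)$ is a cointegral. It vanishes on all indecomposable projectives except the projective cover $P_\one$ of $\one$, where it is a nonzero map $P_\one\to\one\to P_\one$ (\cite{GR2}, \cite{DGGPR}). So it is a multiple of $w_\one$, which gives (2).

The map $\Omega$ sends the internal character $\chi_X\in\Hom(\one,\cL)$ to the open Hopf link colored by $X$ or $X^*$ (\cite{Sh1}, \cite{GR1}). By the definition of the product in $\cL$, the functional $X\star z$ is $z$ composed with multiplication by $\chi_X$. Since $\Lambda$ is an integral, this multiplication can be moved from the first leg of $\Delta\Lambda$ to the second by applying the antipode, which exchanges $\chi_X$ and $\chi_{X^*}$. Thus $\rho(X\star z)=\chi_{X^*}\,\rho(z)$, and (3) follows.
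\end{proof}

\begin{corollary}\label{cor-S}
Put $\cU=\cS\cT\cS^{-1}$, and let $R'$ act on $Z$ by multiplication. Then $K\to R'$ is an isomorphism, and
\begin{gather}
\cS(R)=R',\qquad \cS(R')=R,\qquad \cS\fB\cS^{-1}=R',\qquad \cS R'\cS^{-1}=\fB,\label{exchange}\\
\cU\cT\cU=\kappa\,\cS^{-1},\label{braid}\\
(\rad K)\star R'=0.\label{radkills}
\end{gather}
\end{corollary}

\begin{proof}
Lemma \ref{lem-R}(1) and Proposition \ref{prop-S} show that $K\cong R'$, $\cS(R)=R'$ and $\cS\fB\cS^{-1}=R'$. The rest of (\ref{exchange}) follows because $\cS^2$ is an algebra involution preserving $R'$.

Since $\cS^2$ commutes with $\cT$, the relation $\cT\cS\cT\cS\cT=\kappa\cS$ reads $\cT\cU\cT=\kappa\cS^{-1}$. Conjugation by $\cS$ exchanges $\cT$ and $\cU$, and this gives (\ref{braid}).

Finally, $\cS$ maps $(\rad K)\star R'$ into $JR=0$.
\end{proof}

\section{Blocks and the Grothendieck ring}\label{sec-blocks}

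In this section we show that open Hopf links separate the blocks of $\cC$. The first lemma rests on the fact that tensoring with a projective object splits every filtration.

\begin{lemma}\label{lem-proj}
Let $P$ be projective. Then $\phi_P\in R$, and $P\star z=0$ for all $z\in I$.
\end{lemma}

\begin{proof}
Let $g$ be an endomorphism of the functor $M\mapsto M\otimes P$. Let $Q$ be projective and $f\in\End(Q)$. Choose an $f$-stable filtration of $Q$ such that $f$ acts on the $j$-th subquotient $Q_j$ by a scalar $\lambda_j$. All the objects $Q_j\otimes P$ are projective, so $Q\otimes P\cong\bigoplus_jQ_j\otimes P$. By naturality, $g_Q(f\otimes\id)$ is triangular in this decomposition, with diagonal entries $\lambda_jg_{Q_j}$. Therefore (\ref{mtrace}) gives
\begin{equation}\label{triang}
t_Q\big(\tr_P(g_Q)\,f\big)=t_{Q\otimes P}\big(g_Q(f\otimes\id)\big)=\sum_j\lambda_j\,t_{Q_j\otimes P}(g_{Q_j}).
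\end{equation}

First take $g_M=m_{M,P}$ and $f$ nilpotent. Then all $\lambda_j$ vanish, so $t_Q(\phi_Pf)=0$. Hence $\phi_P\in R$ by Lemma \ref{lem-R}(2).

Now take $g_M=z_{M\otimes P}$ with $z\in I$. Every trace on the right of (\ref{triang}) vanishes, so $t_Q((P\star z)f)=0$ for all $Q$ and $f$. Hence $P\star z=0$.
\end{proof}

The next lemma also follows from the modular invariance of the Higman ideal, proved in \cite{La}, \cite{CW}, \cite{GR2} in increasing generality. We give a direct argument.

\begin{lemma}\label{lem-nonzero}
For each block $b$ there is a projective object $P$ with $\phi_Pe_b\neq0$.
\end{lemma}

\begin{proof}
Let $Q$ be a nonzero projective object of $b$. Its class in $K$ is nonzero because $k$ has characteristic zero, so $\phi_Q\ne0$. Since $\phi_Q\in R$ and $R\cap I=0$, there is a projective $P$ with $t_P(\phi_Q)\neq0$. By (\ref{mtrace}),
$$t_Q(\phi_P)=t_{Q\otimes P}(c_{P,Q}c_{Q,P})=t_{P\otimes Q}(c_{Q,P}c_{P,Q})=t_P(\phi_Q)\ne0.$$
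So $\phi_P$ does not vanish on $Q$.
\end{proof}

\begin{theorem}[Linkage principle]\label{thm-link}
Every idempotent $e_b$ lies in $R'$. Hence $K\cong R'$ is the product of the local algebras $K_b=R'e_b$. Moreover, $K_b=k$ if and only if $b$ is semisimple.
\end{theorem}

\begin{proof}
Let $z\in I$. By Lemma \ref{lem-proj} and Proposition \ref{prop-S}(3), we have $\phi_P\,\cS(z)=0$ for every projective $P$. By Lemma \ref{lem-nonzero}, $\cS(z)e_b$ is then not invertible in the local algebra $Ze_b$, for any $b$. So $\cS(I)\subset J$, and
$$Z=\cS(R)+\cS(I)=R'+J.$$
Thus the subalgebra $R'$ maps onto $Z/J$ with nilpotent kernel, and the class of $e_b$ lifts to an idempotent of $R'$. Idempotents lift uniquely in the commutative algebra $Z$, so $e_b\in R'$.

If $b$ is semisimple, then $Ze_b=k$. Suppose it is not, and choose $P$ as in Lemma \ref{lem-nonzero}. The nonzero element $\phi_Pe_b$ lies in $K_b$ and in the ideal $R$. It is not invertible in $Ze_b$, since $e_b\notin R$ by Lemma \ref{lem-R}(3). Hence $K_b\neq k$.
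\end{proof}

This proves parts (1) and (2) of Theorem \ref{thm-cat}. Explicitly, two simple objects lie in the same block if and only if every $\phi_X$ acts on them by the same scalar. The consequence that we need next is
\begin{equation}\label{thetas}
\theta_s^{\pm1}\in R'.
\end{equation}

\section{The nilpotent rank of the twist}\label{sec-rank}

We now compare $N$ with the radical of $K$. The following lemma uses the familiar expansion of a link in a solid torus into colored cores (cf.\ \cite{RJ}).

\begin{lemma}\label{lem-sat}
For every $a\in K$ and every integer $j\ge0$ we have $a\star(\theta^jR')\subset\theta^jR'$.
\end{lemma}

\begin{proof}
For objects $X$, $Y$ and $M$,
$$\big(X\star(\theta^j\phi_Y)\big)_M=\theta_M^j\,y_M,\qquad y_M=\tr_X\Big(m_{M,X}^j\,(\id\otimes\theta_X^j)\,(\phi_Y)_{M\otimes X}\Big).$$
We must show that $y\in R'$. The morphism $y_M$ is the invariant \cite{RT} of a framed tangle. This tangle consists of a straight untwisted open strand colored by $M$, and of two closed components colored by $X$ and $Y$.

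The closed components lie in the solid torus which is the complement of the open strand. Any link in this solid torus is isotopic to the closure of a tangle around that strand. Therefore
$$y_M=\tr_U\big(m_{M,U}(\id\otimes f)\big),$$
where $U$ is a tensor product of copies of $X$, $Y$ and their duals, and $f\in\End(U)$ is independent of $M$. Choose an $f$-stable filtration of $U$ with subquotients $U_i$ on which $f$ acts by scalars $\lambda_i$. Additivity of the partial trace gives $y=\sum_i\lambda_i\phi_{U_i}\in R'$.
\end{proof}

Let $s$ be an indeterminate. Since $N$ is nilpotent, $e^{sN}\in Z[s]$. For $d\geq0$ define
$$\cE_d=\{p\in e^{sN}R'[s]:\ \deg p\le d\},\qquad H_d=\{p(0):p\in\cE_d\}\subset R',$$
and put $\cE_{-1}=0$. We let $K$ act on $Z[s]$ by $\star$, coefficientwise.

\begin{lemma}\label{lem-E} We have:
\begin{enumerate}
\item $\cE_d$ and $H_d$ are stable under $\fB$ and under multiplication by $R'$.
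\item $(\rad K)^{d+1}\star\cE_d=0$.
\item $(\rad K)^{d+1}\star(\theta H_d)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{thetas}) we have $\theta^jR'=e^{jN}R'$. So for $a\in K$ and $y\in R'$, the polynomial
$$e^{-sN}\big(a\star(e^{sN}y)\big)\in Z[s]$$
takes values in $R'$ at all integers $s\ge0$, by Lemma \ref{lem-sat}. Hence it lies in $R'[s]$. Thus $\fB$ preserves $e^{sN}R'[s]$, and it does not raise degrees. The same is clear for multiplication by $R'$. This proves (1).

Let $a\in\rad K$ and $p\in\cE_d$. Since $p(0)\in R'$, the polynomial $a\star p$ vanishes at $s=0$ by (\ref{radkills}). Write $a\star p=e^{sN}y(s)$ with $y(s)\in R'[s]$. Then $y(0)=0$, so $a\star p\in s\,\cE_{d-1}$. Part (2) follows by induction on $d$.

If $p\in\cE_d$, then $\tilde p(s)=e^{N}p(s-1)$ also lies in $\cE_d$, and $\tilde p(1)=e^Np(0)$. So by (2), $(\rad K)^{d+1}$ annihilates $e^NH_d$. By (1) and (\ref{thetas}), $e^NH_d=\theta H_d$. This proves (3).
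\end{proof}

\begin{theorem}\label{thm-rank}
Let $y\in R'$ and $d\geq 0$. If $N^{d+1}y=0$, then $(\rad R')^{d+1}y=0$.
\end{theorem}

\begin{proof}
The polynomial $e^{sN}y$ has degree at most $d$, so $y\in H_d$.

We claim that $\cU$ preserves $H_d$. Since $JR=0$, the operator $\cT$ acts on $R$ as multiplication by $\theta_s\in R'$. By (\ref{exchange}), $\cU=\cS\cT\cS^{-1}$ therefore agrees on $R'$ with an element of $\fB$. The claim follows from Lemma \ref{lem-E}(1).

Hence $\cT\cU y\in\theta H_d$, and this vector is annihilated by $(\rad K)^{d+1}$ by Lemma \ref{lem-E}(3). The operator $\cU$ commutes with $\fB=\cS R'\cS^{-1}$, because $\cT$ commutes with $R'$. Using (\ref{braid}) we get
$$(\rad K)^{d+1}\star\cS^{-1}y=\kappa^{-1}\,\cU\big((\rad K)^{d+1}\star\cT\cU y\big)=0.$$
Now apply $\cS$ and use Proposition \ref{prop-S}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cat}]
Parts (1) and (2) are Theorem \ref{thm-link}. That theorem also allows us to take $y=e_b$ and $d=r_b-1$ in Theorem \ref{thm-rank}. We obtain $(\rad K_b)^{r_b}=0$, which is (3).
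\end{proof}

Combining parts (2) and (3), we get:

\begin{corollary}\label{cor-block}
A block of $\cC$ is semisimple if and only if $\theta$ acts on it by a scalar. The category $\cC$ is semisimple if and only if $\theta$ is the identity on the block of $\one$.
\end{corollary}

For the second statement, recall that $\cC$ is semisimple as soon as $\one$ is projective.

Ng and Schauenburg \cite{NS} proved that the projective representation of $SL_2(\Z)$ attached to a semisimple modular category has finite image. In the non-semisimple case $\cT$ is not diagonalizable, so we obtain the converse.

\begin{corollary}
The projective representation of $SL_2(\Z)$ on $Z$ has finite image if and only if $\cC$ is semisimple.
\end{corollary}

\section{Logarithmic modules}\label{sec-voa}

Here $k=\C$. Let $L(0)_{\rm nil}$ be the nilpotent part of $L(0)$. The {\em $L(0)$-nilpotent rank} of a module is the least $r$ such that $L(0)_{\rm nil}^r$ vanishes on it. A module is {\em logarithmic} if its rank is at least $2$. We use the following known result.

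\begin{theorem}\label{thm-mcrae}
If $V$ is strongly finite, then $\Rep V$ is a modular tensor category with twist $e^{2\pi iL(0)}$.
\end{theorem}

The finite braided monoidal structure is constructed in \cite{HLZ}, \cite{H}. Rigidity is proved in the preprint \cite{McR2}. Given rigidity, $\Rep V$ is a non-degenerate ribbon category by \cite{McR1}. A reader who prefers not to rely on \cite{McR2} may add the rigidity of $\Rep V$ to the hypotheses of Theorem \ref{thm-voa} and of this section.

\begin{proof}[Proof of Theorem \ref{thm-voa}]
In $\Rep V$ we have $N=2\pi iL(0)_{\rm nil}$, so we can apply Corollary \ref{cor-block}. It remains to recall that a $C_2$-cofinite $V$ is rational if and only if $\Rep V$ is semisimple. Indeed, every weak module is a sum of grading-restricted generalized submodules (\cite{Mi}, \cite{McR1}).
\end{proof}

In the same way, Theorem \ref{thm-cat} gives:

\begin{corollary}\label{cor-rank}
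Let $V$ be strongly finite. The number of blocks of $\Rep V$ equals the number of complex characters of its Grothendieck ring. Each block $b$ contains a module whose $L(0)$-nilpotent rank is at least the Loewy length of $K_b$.
\end{corollary}

\begin{example}
The Grothendieck algebra of $\W(p)$ is $\C^2\times(\C[x]/(x^2))^{p-1}$ \cite{FHST}. This accounts for the $p+1$ blocks and for the logarithmic modules of rank $2$. For a tensor product of $d$ triplet algebras the bound is $d+1$, and it is attained. For the even part of $d$ pairs of symplectic fermions the Loewy length is $2$ \cite{GR1}, while there is a module of rank $d+1$ \cite{Ab}. So the inequality can be strict.
\end{example}

The method of \cite{AM2} detects logarithmic modules through repeated roots of a polynomial in $[\omega]$. For strongly finite algebras this method always succeeds, provided that one passes to a higher Zhu algebra $A_m(V)$ \cite{DLM}. Let $h_-$ and $h_+$ be the smallest and the largest conformal weight of an irreducible module in the block of $V$. They are integers, because $\theta_s=1$ on this block.

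\begin{corollary}\label{cor-crit}
Let $V$ be strongly finite, and put $m=h_+-h_-$. The following are equivalent.
\begin{enumerate}
\item $V$ is rational.
\item The minimal polynomial of $[\omega]$ in $A_m(V)$ has no repeated roots.
\item No pseudo-trace function of $V$ involves $\log q$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $V$ is rational, then $A_m(V)$ is semisimple \cite{DLM}. Since $[\omega]$ is central, (2) holds.

If $V$ is not rational, Theorem \ref{thm-voa} gives a logarithmic module $M$ in the block of $V$. The submodule $L(0)_{\rm nil}M$ contains an irreducible module. Hence $L(0)_{\rm nil}\ne0$ on a generalized weight space $M_{[h]}$ with $h_-\le h\le h_+$. This space is an $A_m(V)$-module on which $[\omega]$ acts as $L(0)$, so (2) fails.

For (3), let $G$ be a projective generator. Gui and Zhang \cite{GZ} proved that the pseudo-trace construction $\psi\mapsto F_\psi(v,\tau)$ is an isomorphism from the symmetric linear functions on $\End(G)^{op}$ onto the vacuum torus conformal blocks. If $c$ is the central charge, then
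$$F_\psi(v,\tau+1)=e^{-2\pi ic/24}\,F_{\psi(\theta\,\cdot)}(v,\tau).$$
The symmetric functions form a free $Z$-module of rank one. So the shift $\tau\mapsto\tau+1$ is diagonalizable if and only if $N=0$. It is diagonalizable exactly when (3) holds, and $N=0$ exactly when (1) holds.
\end{proof}

\begin{remark}
Simplicity cannot be dropped from Theorem \ref{thm-voa}. If $U$ is strongly finite and rational, then $U\otimes\C[\epsilon]/(\epsilon^2)$ is self-contragredient, $C_2$-cofinite and irrational, but $L(0)$ is semisimple on all its modules. The algebras $\W_{2,p}$ of \cite{AM2} are not simple, so our theorem does not apply to them.
\end{remark}

Our proof does not say which projective modules in a block are logarithmic. We expect that all of them are.

\begin{conjecture}
If $V$ is strongly finite, then every indecomposable projective module which is not irreducible is logarithmic.
\end{conjecture}

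\noindent This would allow one to take $m=0$ in Corollary \ref{cor-crit}.

\section{The exponent of a Hopf algebra}\label{sec-exp}

In this part we prove Theorem \ref{thm-exp}. The Drinfeld center of a finite tensor category need not be ribbon, so we first remove the twist from Corollary \ref{cor-block}. An endomorphism is called {\em semisimple} if it is annihilated by a polynomial without repeated roots.

\begin{proposition}\label{prop-nonribbon}
Let $\cB$ be a non-degenerate braided finite tensor category over $k$. If $m_{X,Y}$ is semisimple for all $X,Y\in\cB$, then $\cB$ is semisimple.
\end{proposition}

\begin{proof}
{\em Step 1: a modular category.} We use the ribbon extension of \cite{RT}. Define $\zeta\in\mathrm{Aut}(\id_\cB)$ by
$$\mathrm{ev}_X\circ m_{X^*,X}=\mathrm{ev}_X\circ(\id\otimes\zeta_X^{-1}).$$
Then $\zeta_{X\otimes Y}=(\zeta_X\otimes\zeta_Y)m_{X,Y}^2$ and $\zeta_{X^*}=\zeta_X^*$. Let $\widetilde\cB$ be the category of pairs $(X,\vartheta)$, where $\vartheta\in\mathrm{Aut}(X)$ satisfies $\vartheta^2=\zeta_X$. With the operations
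$$(X,\vartheta)\otimes(Y,\vartheta')=\big(X\otimes Y,(\vartheta\otimes\vartheta')m_{X,Y}\big),\qquad (X,\vartheta)^*=(X^*,\vartheta^*),$$
it is a finite ribbon category with twist $\vartheta$. Put $\sigma=(\one,-1)$. Then $O=\one\oplus\sigma$ is a commutative algebra in $\widetilde\cB$, and the tensor category $\widetilde\cB_O$ of $O$-modules is equivalent to $\cB$.

The category $\cB$ is unimodular, since it is non-degenerate \cite[\S8.10]{EGNO}. A square root of $\zeta$ in $\End(\id_\cB)$ identifies the abelian category $\widetilde\cB$ with $\cB\oplus\cB$, so $\widetilde\cB$ is unimodular too. In a unimodular ribbon category the pivotal structure squares to the Radford isomorphism \cite[\S8.10]{EGNO}; that is, the category is spherical. Shimizu \cite{Sh3} proved that the center of a spherical finite tensor category is modular. Hence $\cC=\cZ(\widetilde\cB)$ is a modular tensor category.

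{\em Step 2: the block of $\one$.} Regard $\sigma$ and $O$ as objects of $\cC$ by means of the braiding of $\widetilde\cB$. The automorphism $m_{\sigma,M}$ equals $\pm1$ on each block of $\cC$. Let $\cC_0$ be the sum of the blocks on which it equals $+1$. It contains $\one$ and is closed under tensor products.

The functor $M\mapsto M\otimes O$ is a faithful braided functor from $\cC_0$ to the category of local $O$-modules in $\cC$. By Schauenburg's theorem \cite{Sc} and the non-degeneracy of $\cB$, the latter category is braided equivalent to
$$\cZ(\widetilde\cB_O)\simeq\cZ(\cB)\simeq\cB\boxtimes\cB^{rev}.$$
Every object of $\cB\boxtimes\cB^{rev}$ is a quotient of one of the form $X\boxtimes Y$, so its squared braiding is semisimple. Hence $m_{M,M'}$ is semisimple for all $M,M'\in\cC_0$.

{\em Step 3: the twist.} Take unipotent parts in the identity $\theta_{M\otimes M'}=(\theta_M\otimes\theta_{M'})m_{M,M'}$, whose factors commute. We get
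$$N_{M\otimes M'}=N_M\otimes\id+\id\otimes N_{M'}\qquad(M,M'\in\cC_0).$$
Suppose that $N_M^r\ne0=N_M^{r+1}$ for some $M\in\cC_0$ and $r\geq1$. Then for every $j\ge1$,
$$\big(N_{M^{\otimes j}}\big)^{jr}=\frac{(jr)!}{(r!)^j}\,(N_M^r)^{\otimes j}\neq0.$$
This is impossible, because $N$ is a nilpotent element of $Z$. So $N=0$ on $\cC_0$, and $\cC$ is semisimple by Corollary \ref{cor-block}.

The forgetful functors $\cC\to\widetilde\cB\to\cB$ are surjective tensor functors, so they preserve projective objects \cite[\S6.1]{EGNO}. Thus $\one$ is projective in $\cB$, and $\cB$ is semisimple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exp}]
If $\cA$ is semisimple, then so is $\cZ(\cA)$, and its squared braiding has finite order by Vafa's theorem \cite{E}.

Conversely, $\cZ(\cA)$ is non-degenerate \cite[\S8.6]{EGNO}, and an automorphism of finite order is semisimple. So $\cZ(\cA)$ is semisimple by Proposition \ref{prop-nonribbon}. The forgetful functor $\cZ(\cA)\to\cA$ is surjective, and therefore $\cA$ is semisimple as well.

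Now let $H$ be a finite-dimensional Hopf algebra. We may extend scalars to an algebraically closed field. Let $\mathcal R$ be the $R$-matrix and $u$ the Drinfeld element of $D(H)$. Then
$$\Delta(u)=(\mathcal R_{21}\mathcal R)^{-1}(u\otimes u),$$
and the two factors commute. If $u^n=1$, it follows that $(\mathcal R_{21}\mathcal R)^n=1$. Hence $\Rep H$ is semisimple by the first part. The converse is proved in \cite{EG1}.
\end{proof}

\begin{thebibliography}{DGGPR}

\bibitem[Ab]{Ab} T. Abe, A $\Z_2$-orbifold model of the symplectic fermionic vertex operator superalgebra, {\em Math. Z.} {\bf 255} (2007), 755--792.

\bibitem[AM1]{AM1} D. Adamovi\'c and A. Milas, On the triplet vertex algebra $\W(p)$, {\em Adv. Math.} {\bf 217} (2008), 2664--2699.

\bibitem[AM2]{AM2} D. Adamovi\'c and A. Milas, On $\W$-algebra extensions of $(2,p)$ minimal models: $p>3$, {\em J. Algebra} {\bf 344} (2011), 313--332; {\tt arXiv:1101.0803}.

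\bibitem[AM3]{AM3} D. Adamovi\'c and A. Milas, An explicit realization of logarithmic modules for the vertex operator algebra $\W_{p,p'}$, {\em J. Math. Phys.} {\bf 53} (2012), 073511.

\bibitem[AV]{AV} D. Adamovi\'c and I. Vukorepa, A $C_2$-cofinite non-rational principal $W$-algebra of type $D_4$, {\tt arXiv:2611.28661}.

\bibitem[CW]{CW} M. Cohen and S. Westreich, Characters and a Verlinde-type formula for symmetric Hopf algebras, {\em J. Algebra} {\bf 320} (2008), 4300--4316.

\bibitem[CG]{CG} T. Creutzig and T. Gannon, Logarithmic conformal field theory, log-modular tensor categories and modular forms, {\em J. Phys. A} {\bf 50} (2017), 404004.

\bibitem[DGGPR]{DGGPR} M. De Renzi, A. Gainutdinov, N. Geer, B. Patureau-Mirand and I. Runkel, 3-dimensional TQFTs from non-semisimple modular categories, {\em Selecta Math.} {\bf 28} (2022), no. 42.

\bibitem[DLM]{DLM} C. Dong, H. Li and G. Mason, Vertex operator algebras and associative algebras, {\em J. Algebra} {\bf 206} (1998), 67--96.

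\bibitem[E]{E} P. Etingof, On Vafa's theorem for tensor categories, {\em Math. Res. Lett.} {\bf 9} (2002), 651--657.

\bibitem[EG1]{EG1} P. Etingof and S. Gelaki, On the exponent of finite-dimensional Hopf algebras, {\em Math. Res. Lett.} {\bf 6} (1999), 131--140.

\bibitem[EG2]{EG2} P. Etingof and S. Gelaki, On the quasi-exponent of finite-dimensional Hopf algebras, {\em Math. Res. Lett.} {\bf 9} (2002), 277--287.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, {\em Tensor Categories}, Math. Surveys Monogr. 205, AMS, 2015.

\bibitem[FHST]{FHST} J. Fuchs, S. Hwang, A. Semikhatov and I. Tipunin, Nonsemisimple fusion algebras and the Verlinde formula, {\em Comm. Math. Phys.} {\bf 247} (2004), 713--742.

\bibitem[GR1]{GR1} A. Gainutdinov and I. Runkel, The non-semisimple Verlinde formula and pseudo-trace functions, {\em J. Pure Appl. Algebra} {\bf 223} (2019), 660--690.

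\bibitem[GR2]{GR2} A. Gainutdinov and I. Runkel, Projective objects and the modified trace in factorisable finite tensor categories, {\em Compos. Math.} {\bf 156} (2020), 770--821.

\bibitem[GKP]{GKP} N. Geer, J. Kujawa and B. Patureau-Mirand, M-traces in (non-unimodular) pivotal categories, {\em Algebr. Represent. Theory} {\bf 25} (2022), 759--776.

\bibitem[GZ]{GZ} B. Gui and H. Zhang, How are pseudo-$q$-traces related to (co)ends?, {\tt arXiv:2508.04532}.

\bibitem[H]{H} Y.-Z. Huang, Cofiniteness conditions, projective covers and the logarithmic tensor product theory, {\em J. Pure Appl. Algebra} {\bf 213} (2009), 458--475.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic tensor product theory for generalized modules for a conformal vertex algebra, {\tt arXiv:0710.2687}.

\bibitem[La]{La} A. Lachowska, On the center of the small quantum group, {\em J. Algebra} {\bf 262} (2003), 313--331.

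\bibitem[LZ]{LZ} K. Li and S. Zhu, On the exponent of finite-dimensional non-cosemisimple Hopf algebras, {\em Comm. Algebra} {\bf 47} (2019), 4476--4495.

\bibitem[Ly]{Ly} V. Lyubashenko, Modular transformations for tensor categories, {\em J. Pure Appl. Algebra} {\bf 98} (1995), 279--327.

\bibitem[McR1]{McR1} R. McRae, On rationality for $C_2$-cofinite vertex operator algebras, {\tt arXiv:2108.01898}.

\bibitem[McR2]{McR2} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, {\tt arXiv:2611.17732}.

\bibitem[Mi]{Mi} M. Miyamoto, Modular invariance of vertex operator algebras satisfying $C_2$-cofiniteness, {\em Duke Math. J.} {\bf 122} (2004), 51--91.

\bibitem[NS]{NS} S.-H. Ng and P. Schauenburg, Congruence subgroups and generalized Frobenius--Schur indicators, {\em Comm. Math. Phys.} {\bf 300} (2010), 1--46.

\bibitem[RT]{RT} N. Reshetikhin and V. Turaev, Ribbon graphs and their invariants derived from quantum groups, {\em Comm. Math. Phys.} {\bf 127} (1990), 1--26.

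\bibitem[RJ]{RJ} M. Rosso and V. Jones, On the invariants of torus knots derived from quantum groups, {\em J. Knot Theory Ramifications} {\bf 2} (1993), 97--112.

\bibitem[Sc]{Sc} P. Schauenburg, The monoidal center construction and bimodules, {\em J. Pure Appl. Algebra} {\bf 158} (2001), 325--346.

\bibitem[Sh1]{Sh1} K. Shimizu, The monoidal center and the character algebra, {\em J. Pure Appl. Algebra} {\bf 221} (2017), 2338--2371.

\bibitem[Sh2]{Sh2} K. Shimizu, Non-degeneracy conditions for braided finite tensor categories, {\em Adv. Math.} {\bf 355} (2019), 106778.

\bibitem[Sh3]{Sh3} K. Shimizu, Ribbon structures of the Drinfeld center of a finite tensor category, {\em Kodai Math. J.} {\bf 46} (2023), 75--114.

\bibitem[WY]{WY} H. Wang and J. Yang, Equivalence between rationality and modular invariance under $C_2$-cofiniteness, {\tt arXiv:2610.36565}.

\end{thebibliography}
\end{document}
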